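\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\nin}{\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\sect}[1]{\bs\bs\centerline{\bf #1}\bs\nin}
\newcommand{\sub}[1]{\ms\nin{\bf #1}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\Af}{{\mathbf A}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\Ab}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Xf}{{\mathfrak X}}
\newcommand{\Uf}{{\mathfrak U}}
\newcommand{\Xb}{\overline X}
\newcommand{\Zb}{\overline Z}
\newcommand{\fb}{\overline f}
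\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega^{\bullet}}
\newcommand{\an}{{\rm an}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\RG}{R\Gamma}
\newcommand{\simto}{\buildrel\sim\over\longrightarrow}
\begin{document}
\title[Vanishing cycles with torsion coefficients]
{Kontsevich's formula for vanishing cycles\\ with torsion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a $p$-adic form of Kontsevich's formula for vanishing cycles.
It holds for any function on any algebraic variety and any constructible
complex of $\Z/p^n$-modules. For a function with proper critical locus
on a smooth scheme over the integers of a $p$-adic field, we deduce that
the vanishing cohomology with $\Z/p^n$-coefficients is bounded by the
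cohomology modulo $p^n$ of the twisted de Rham complex, and by that of the
Koszul complex. For the zero function this is the torsion inequality of
Bhatt, Morrow and Scholze. In the Fontaine--Laffaille range, given a
smooth compactification, we show that the Koszul complex computes the
integral vanishing cohomology, including its $p$-torsion.
\end{abstract}
\maketitle

\sect{Introduction}
Let $f$ be a regular function on an algebraic variety $X$ over an
algebraically closed field of characteristic zero. A constructible complex
$G$ on $X$ has a complex of vanishing cycles $\varphi_{f-c}G$ on each fiber
$X_c$ of $f$, see [De1]. The {\it vanishing cohomology} is the finite sum
$$H^k_\varphi(X,f;G):=\bigoplus_c H^{k-1}(X_c,\varphi_{f-c}G).$$
For $f=0$ it is $H^k(X,G)$. When $X$ is smooth over $\C$ and $G=\C$,
it has two algebraic descriptions. Kontsevich's formula, suggested by a
question in [KoSo] and proved by Sabbah and Saito [SaSa], identifies
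$H^k_\varphi\otimes\C((u))$ with the hypercohomology of
$(\Om_X((u)),\,d-u^{-1}df\wedge)$. For $f$ projective, the theorem of
Barannikov and Kontsevich says that $H^k_\varphi$ has the same dimension as
the hypercohomology of the Koszul complex $(\Om_X,df\wedge)$, see [Sab],
[OgVo], and [Mo] for a generalization. Vanishing cycles are defined over
$\Z$, but neither description sees their torsion. We show here that both
have $p$-adic forms which do.
\sk
Fix a prime $p$ and set $\La=\Z/p^n$. Let $C=\C_p$. We choose an
isomorphism $C\cong\C$, so that \'etale and topological vanishing cycles
are identified. Let $A=A_{\inf}$ be Fontaine's ring, let $\xi$ generate the
kernel of $\theta:A\to\OO_C$, and put
$$B:=(A/p^n)[1/\xi]=W_n(C^\flat).$$
A rigid space over $C$ carries the period sheaves
$\Ab_m:=\Ab_{\inf}/(p^n,\xi^m)$. If $\Lc$ is a local system of
$A$-modules of rank one, we define a complex of \'etale sheaves by
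$$\RR_\Lc(G):=\Bigl(R\varprojlim_m\,G\otimes_\La\Ab_m\otimes_A\Lc\Bigr)[1/\xi],$$
and we omit $\Lc$ if it is trivial. Thus $\xi$ takes the place of $u$.
For $G$ constant on a smooth space, this is locally a Koszul complex of
$q$-difference operators, see (1.2). The place of $e^{-t/u}$ is taken by a
local system $\E$ on the analytic affine line, constructed in (1.3).
Set $\RR_f:=\RR_{f^*\E}$.

\sub{Theorem~1.} {\it Let $X$ be a variety over $C$, $f$ a function on $X$,
and $G$ a constructible complex of $\La$-modules. There are isomorphisms of
$B$-modules, functorial in $G$,}
$$H^k\bigl(X^\an,\RR_f(G)\bigr)\cong H^k_\varphi(X,f;G)\otimes_\La B.$$
\sk
The left-hand side determines the finite group $H^k_\varphi$ up to
isomorphism. The separate summands and their monodromy can also be
recovered, see (3.6). Nothing is assumed smooth or proper. As in [SaSa],
the singularities of $f$ at infinity make no contribution.
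\sk
In the case of good reduction we obtain statements that involve only
differential forms. Let $R$ be the ring of integers of a finite extension
of $\Q_p$ in $C$, with ramification index $e$. Let $X$ be a smooth separated
$R$-scheme of finite type, and $f$ a function on it. The {\it critical locus}
is the zero scheme of $df\in\Omega^1_{X/R}$. We write $X/p^n$ for
$X\otimes_RR/p^n$.

\sub{Theorem~2.} {\it Assume that the critical locus is proper over $R$.
Then for all $k$, $n$, and all $s\in R$,}
$$\len H^k_\varphi(X_C,f;\Z/p^n)\le
\tfrac1e\,\len_RH^k\bigl(X/p^n,(\Om,\,s\,d+df\wedge)\bigr).$$
\sk
For $s=1$ the bound is given by the twisted de Rham complex, and for $s=0$
by the Koszul complex. There is no condition on $p$, on $e$, or on the
singularities of $f$. In particular the critical locus need not be flat, and
no resolution of the fibers over $R$ is assumed. For $f=0$ and $s=1$ we
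recover the inequality between the \'etale and de Rham cohomology of a smooth
proper scheme, due to Bhatt, Morrow and Scholze [BMS] (see also [CeKo]).
It can be strict [BMS, \S2]. In the Fontaine--Laffaille range, however,
we obtain an integral form of the Barannikov--Kontsevich theorem.

\sub{Theorem~3.} {\it In Theorem~$2$, assume that $p>2$ and $e=1$. Assume
also that $X$ is open in a connected smooth proper $R$-scheme $\Xb$, and that
$f$ extends to a morphism $\fb:\Xb\to\PP^1_R$ whose reduction modulo $p$ is
smooth along at least one geometric fiber. If $\min(k,\dim X_C)\le p-2$, then
equality holds for $s=0$ and all $n$, and there is an isomorphism of
$R$-modules}
$$H^k\bigl(X,(\Om_{X/R},df\wedge)\bigr)\cong
H^k_\varphi(X_C,f;\Z)\otimes_\Z R.$$
\sk
This isomorphism is not claimed to be canonical. We do not know whether the
compactification can be dispensed with. For arbitrary $p$ and $e$ one
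implication survives.

\sub{Corollary~1.} {\it In Theorem~$2$, assume that $f$ is projective. If
$H^j(X,(\Om_{X/R},df\wedge))$ is torsion-free for $j=k,k+1$, then
$H^j_\varphi(X_C,f;\Z)$ has no $p$-torsion for $j=k,k+1$.}
\ms
We now describe the proofs. In (1.3) we define a class of {\it exponential}
local systems on open subsets $S\subset\Af^{1,\an}$. It contains $\E$, and
also certain Kummer local systems $\K_Q$ on the unit circle $\T$, where
$Q=1-\la\mu$ with $\la$ {\it non-resonant}. Their basic property is the
following.

\sub{Proposition~1.} {\it If $\Lc$ is exponential on $S$ and $h:Y\to S$ is a
smooth morphism of rigid spaces, then $\RR_{h^*\Lc}(\La)=0$.}
\ms
This is an estimate of Tate--Sen type in characteristic $p$ (compare [BeRo]).
For the untwisted functor we need two facts.

\sub{Proposition~2.} {\it Let $G$ be a constructible complex of $\La$-modules
on a variety $X$ over $C$.
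\sk\nin
{\rm(i)} For a closed subvariety $i:Z\to X$ we have
$i^*\RR(G)\simto\RR(i^*G)$.
\sk\nin
{\rm(ii)} We have $\RG(X,G)\otimes_\La B\simto\RG(X^\an,\RR(G))$.}
\ms
For $X$ proper, (ii) is Scholze's primitive comparison theorem [Sc1], [Sc2].
Versions for open varieties with coefficients $\OO^+/p$ are known, see
[LRZ], and $\RR$ is close to the Riemann--Hilbert functor of Bhatt and Lurie
described in [Bh]. The link with differential forms is a twist of the
$A_{\inf}$-cohomology of [BMS].

\sub{Proposition~3.} {\it Let $X$ be a smooth separated $\OO_C$-scheme of
finite type, and $\Xf_\eta$ the generic fiber of its $p$-adic completion.
Let $g$ be a unit on $X$ with proper critical locus, let $\la\in A$ be
non-resonant, and set $Q=1-\la\mu$. There is a perfect complex $M$ of
$A$-modules such that, for all $n$,}
$$\begin{aligned}
M\otimes^L_A\OO_C/p^n&\cong
\RG\bigl(X/p^n,(\Om,\,d+\theta(\la)\,dg/g\,\wedge)\bigr),\\
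M\otimes^L_AB&\cong\RG\bigl(\Xf_\eta,\RR_{g^*\K_Q}(\La)\bigr).
\end{aligned}$$
\sk
Coefficients of this kind for $A_{\inf}$-cohomology were studied by Morrow
and Tsuji [MoTs]. Here the finiteness comes from the $p$-curvature, as in
[OgVo], so that $X$ need not be proper. Applied to the function $1+y^N$,
Proposition~3 provides a kernel which compares the two sides of Theorem~1.
This leads to the local statement from which Theorems~1 and 2 are deduced.

\sub{Theorem~4.} {\it Let $X$, $f$, $G$ be as in Theorem~$1$, and let $\Lc$
be exponential on $S$. With $i_c:X_c\to X$ the inclusions, there is an
isomorphism on $f^{-1}(S)$
$$\RR_{f^*\Lc}(G)\cong\bigoplus_{c\in S(C)}i_{c*}\,\RR(\varphi_{f-c}G)[-1],$$
functorial in $G$ and compatible with \'etale pull-back.}
\ms
The passage from dimension one to the general case uses the
global-to-local argument of Deligne [De2]. Theorem~3 is obtained by
confronting Theorem~2 with the theorem of Fontaine and Messing on the
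\'etale covers of a family over an elliptic curve.
\sk
The use of the $p$-adic logarithm to construct an exponential sheaf goes back
to Ramero [Ra], who worked with $\ell$-adic coefficients, $\ell\ne p$; see
also [AnLB]. Results of Barannikov--Kontsevich type in characteristic $p$,
such as [OgVo] and [Zh], compare the twisted de Rham complex with the Koszul
complex. They do not involve the \'etale cohomology of a lifting.
\sk
Section~1 introduces the exponential local systems and contains the proofs
of Propositions~1 and 2. Section~2 is devoted to Proposition~3. Theorems~4
and 1 are proved in Section~3, and Theorems~2 and 3 in Section~4.

\sub{Notation.} Varieties are separated and of finite type. Constructible
complexes are bounded, and keep their names after analytification. Rigid
spaces are adic spaces with the \'etale topology. Derived categories are
understood as stable $\infty$-categories, so that cones and limits are
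functorial. Fix $\ep=(1,\zeta_p,\zeta_{p^2},\dots)\in\OO_C^\flat$, and set
$$q=[\ep],\qquad\mu=q-1,\qquad\mu_1=[\ep^{1/p}]-1,\qquad\xi=\mu/\mu_1.$$
The images of these elements in $\OO_C^\flat=A/p$ are denoted by the same
letters. There we have $\OO_C^\flat/\xi=\OO_C/p$, $|\xi|=|p|$, and
$|\mu|=|p|^{p/(p-1)}$. Inverting $\mu$ or $\xi$ is therefore the same
operation modulo $p^n$.

\sect{1. Period sheaves and exponential local systems}
This section collects the properties of $\RR_\Lc$ that do not depend on an
integral model. They include Propositions~1 and 2.

\sub{1.1.~The functor $\RR_\Lc$.} The sheaf $\Ab_m$ is first defined on the
pro-\'etale site [Sc1, \S6]. It is flat over $\La$ and is a successive
extension of copies of $\OO^+/p$. By [Sc1, Cor.~3.17] it comes from the
\'etale site, where we consider it. A {\it local system of rank one} is a
compatible system of locally constant sheaves, free of rank one over the
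rings $A/(p,\xi)^m$.
\sk
The functor $\RR_\Lc$ is exact and commutes with \'etale localization. There
are pull-back morphisms, a morphism $G\otimes_\La B\to\RR(G)$, and products
$$\RR(G)\otimes^L_B\RR_\Lc(G')\to\RR_\Lc(G\otimes^L_\La G').$$
If $G$ is a complex of $\F_p$-modules, then $\RR_\Lc(G)$ depends only on
$\Lc/p$ and can be computed with $n=1$.
\sk
Let $\pi:X'\to X$ be a proper morphism of varieties. For a constructible
$\F_p$-sheaf $G$ on $X'$, the morphisms
$R^k\pi_*G\otimes\OO^+/p\to R^k\pi_*(G\otimes\OO^+/p)$ are almost isomorphisms
on $X^\an$, by [Sc2, Thm.~3.13]. Almost zero modules are stable under
extensions and derived limits, and vanish when $\xi$ is inverted. So for any
constructible complex $G$ of $\La$-modules we get
$$\RR_\Lc(R\pi_*G)\simto R\pi_*\RR_{\pi^*\Lc}(G)\leqno(1.1.1)$$
over any open subset of $X^\an$ on which $\Lc$ is defined.
\sk
We use two standard facts about an arbitrary bounded below complex $F$ on a
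rigid space, see [Hu, \S\S2.4, 2.6]. First, proper direct image commutes with
restriction of $F$ to a closed subvariety of the base. Second, for $V$
affinoid and $D$ running over the closed discs centered at $0$,
$$\RG(0\times V,F)=\varinjlim_D\,\RG(D\times V,F).\leqno(1.1.2)$$

\sub{1.2.~Kummer local systems and Koszul complexes.} The $p$-power roots of
the coordinate $z$ form a $\Z_p$-torsor over $\Gm^\an$. Its generator $\gamma$
multiplies $z^{1/p^j}$ by $\zeta_{p^j}$. For $Q\in A$ with $Q^{p^j}\to1$, let
$\K_Q$ be the local system associated with the character
$\gamma\mapsto Q^{-1}$. It is invariant under multiplicative translations up
to isomorphism, and its pull-back by $z\mapsto z^p$ is $\K_{Q^p}$.
\sk
An affinoid is {\it small} if it has a morphism to $\T^d$ composed of rational
embeddings and finite \'etale morphisms. Small affinoids form a basis of the
\'etale site of a smooth rigid space. Let $U$ be an affinoid and $\Sigma$ a
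finite family of units on $U$. Assume that the $\Z_p^\Sigma$-torsor $U_\Sigma$
of their $p$-power roots is affinoid perfectoid. This holds if $U$ is small
and $\Sigma$ contains its coordinates [Sc1, \S4]. Put
$$P^+:=\widehat\OO^{\flat+}(U_\Sigma),\qquad P:=P^+[1/\xi].$$
For $g\in\Sigma$, let $K_Q(U,\Sigma)$ be the tensor product of $W(P^+)$ with
the exterior algebra on symbols $\omega_h$ ($h\in\Sigma$), with differential
$$(\gamma_g-Q)\,\omega_g\wedge\ +\sum_{h\ne g}(\gamma_h-1)\,\omega_h\wedge.$$
By the almost acyclicity of affinoid perfectoids [Sc1, Thm.~6.5] and the
description of continuous group cohomology in [BMS, Lemma~7.3], we have
$$\RG\bigl(U,\RR_{g^*\K_Q}(\La)\bigr)=
\bigl(K_Q(U,\Sigma)/p^n\bigr)[1/\xi].\leqno(1.2.1)$$

For $n=1$ this is a bounded complex of $C^\flat$-Banach spaces of countable
type. If $V$ is small, the complex for $U\times V$ is the completed tensor
product of the complexes for $U$ and $V$. Suppose that the complex for $U$
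has finite dimensional cohomology. Its differentials then have closed images,
and closed subspaces of a Banach space of countable type have closed
complements. So it is continuously homotopy equivalent to its cohomology.
In this case the product gives
$$H^*\bigl(U,\RR_{g^*\K_Q}(\F_p)\bigr)\otimes_{C^\flat}
H^*\bigl(V,\RR(\F_p)\bigr)\simto
H^*\bigl(U\times V,\RR_{g^*\K_Q}(\F_p)\bigr).\leqno(1.2.2)$$

\sub{1.3.~Exponential local systems.} We call $\la\in A$ {\it non-resonant}
if its image in the residue field $\overline\F_p$ does not belong to $\F_p$.
For such $\la$ and $Q=1-\la\mu$, we have in $\OO_C^\flat$
$$|\ep^i-Q|\ge|\mu|\qquad\hbox{for all }i\in\Z[1/p].\leqno(1.3.1)$$
Indeed, $\ep^i-Q\equiv(i+\la)\mu$ modulo $\mu^2$ if $i\in\Z$, and
$|\ep^i-1|>|\mu|$ otherwise.
\sk
A local system $\Lc$ of rank one on an open subset $S\subset\Af^{1,\an}$ is
{\it exponential} if, \'etale locally on $S$, we have
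$\Lc/p\cong z^*\K_Q/p$ for an \'etale morphism $z$ to $\T$ and some $Q$ as
above. Thus $\K_Q$ itself is exponential on $\T$.
\sk
To define $\E$, fix such a $Q$. Let $Q_j\in A$ be the Teichm\"uller lift of
the $p^j$-th root of $Q\bmod p$. On the disc $\{|p^jt|\le|p|^2\}$ put
$$\E:=\exp(p^jt)^*\K_{Q_j}.$$
These local systems glue because $Q_{j+1}^p=Q_j$. On the finite \'etale cover
$z^{p^j}=\exp(p^jt)$ of this disc, the function $z$ is an \'etale morphism to
$\T$, and $\E=z^*\K_{Q_0}$. Hence $\E$ is exponential on $\Af^{1,\an}$.

\sub{1.4.~Proof of Proposition~1.} We may assume that $n=1$, $S=\T$, and
$\Lc=\K_Q$. Since $h$ is smooth, the small affinoids $U$ whose first
coordinate $z_1$ equals $h$ form a basis of the \'etale site of $Y$. Let
$\Sigma=\{z_1,\dots,z_d\}$. By (1.2.1) it suffices to show that $\gamma_1-Q$
is bijective on $P$. The Frobenius automorphism of $P$ commutes with
$\gamma_1$. So it is enough to find $j$ and $r$ such that
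$$\delta:=(\gamma_1-Q^{1/p^r})^{p^j}=\gamma_1^{p^j}-Q^{p^{j-r}}$$
is bijective on $P$.
\sk
Choose $\varpi\in\OO_C^\flat$ with $|\varpi|^4=|\xi|$. Let $U_j\to U$ be the
cover given by the $p^j$-th roots of the coordinates. By [Sc1, Lemma~4.5],
for $j$ large the morphism
$$\widehat{\bigoplus}_i\,\OO^+(U_j)\,z^i\to\widehat\OO^+(U_\Sigma),
\qquad i\in\bigl(\Z[1/p]\cap[0,p^{-j})\bigr)^d,$$
is injective with cokernel killed by $p^{1/4}$. Fix such a $j$. Reducing
modulo $p$, we get a morphism
$$\iota:\bigoplus_i\,\bigl(\OO^+(U_j)/p\bigr)z^i\to P^+/\xi$$
which commutes with $\delta$, and whose kernel and cokernel are killed by
$\varpi$. On the summand of index $i$, the operator $\delta$ is the scalar
$$\ep^{i_1p^j}-Q^{p^{j-r}}=(\ep^{i_1p^r}-Q)^{p^{j-r}}.$$
By (1.3.1) we can choose $r$ so large that all these scalars divide $\varpi$.
The kernel and cokernel of $\delta$ are then killed by $\varpi$ on the source
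of $\iota$, and hence by $\varpi^3$ on $P^+/\xi$.
\sk
If $x\in P^+$ and $\delta x=0$, it follows that $x\in\varpi P^+$. Iterating,
we get $x=0$. It also follows that
$\varpi^3P^+\subset\delta P^++\varpi\cdot\varpi^3P^+$, and so
$\varpi^3P^+\subset\delta P^+$ by completeness. Therefore $\delta$ is
bijective on $P$, and Proposition~1 is proved.

\sub{1.5.~A Poincar\'e lemma.} Let $V$ be small, and write $H^k(U)$ for
$H^k(U,\RR(\F_p))$. Let $D'\subset D$ be concentric closed discs whose radii
have ratio $|p|^5$. We claim that the image of
$H^k(D\times V)\to H^k(D'\times V)$ comes from $H^k(V)$.
\sk
We may take $D=\{|z-1|\le|p|^{-2}\}$ and $D'=\{|z-1|\le|p|^3\}$. Then
$$D'\subset\T\subset U\subset D,\qquad\hbox{where }
U:=\{|p|^2\le|z|\le|p|^{-2}\}.$$
For $U$ and $\Sigma=\{z\}$, the ring $P$ consists of the series
$\sum a_iz^i$, with $i\in\Z[1/p]$, such that $|a_i|\,|p|^{-2|i|}\to0$. Here
$|i|$ is the usual absolute value. The complex (1.2.1) is the direct sum of
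the part $i=0$, spanned by $1$ and the Kummer class of $z$, and the part
$i\ne0$. On the latter the differential multiplies $z^i$ by $\ep^i-1$, and
$$|\ep^i-1|=|\mu|^{p^{v_p(i)}}\ge|\mu|^{|i|}\ge|p|^{2|i|}.$$
Division by $\ep^i-1$ is thus a bounded operator from series on $U$ to series
on $\T$. So the restriction to $\T$ of the part $i\ne0$ is null-homotopic by
a continuous homotopy. It remains so after taking the completed tensor product
with the complex for $V$. The Kummer class vanishes on $D'$, since $z$ has a
$p$-th root there. This proves the claim.
\sk
Now $H^k(D\times V)$ is the direct sum of $H^k(V)$ and the kernel of
restriction to the center, and the claim says that this kernel dies on
$D'\times V$. Passing to the limit over small and over large discs, we get
$$\varinjlim_D\,H^k(D\times V)=H^k(V),\qquad
H^k(\Af^{1,\an}\times V)=H^k(V).\leqno(1.5.1)$$

\sub{1.6.~Generators.} Let $Z$ be a closed subvariety of a variety $X$.
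Consider the proper morphisms $\pi:Y\to X$ such that $Y$ is smooth and
connected, and $\pi^{-1}(Z)$ is either $Y$ or a divisor with simple normal
crossings (possibly empty). The complexes $R\pi_*\F_p$ generate the category
of constructible complexes of $\La$-modules, under shifts, cones and direct
summands.
\sk
We recall the argument, which is by induction on the dimension of the
support. It suffices to treat the extension by zero of a local system $L$ of
$\F_p$-vector spaces on a smooth connected locally closed subvariety $U$.
On the cover $U'\to U$ defined by a $p$-Sylow subgroup of the monodromy group,
$L$ is a successive extension of constant sheaves. Moreover $L$ is a summand
of the direct image of its pull-back to $U'$. So we need only treat the direct
image with proper supports of $\F_p$ under $U'\to X$. By resolution of
singularities this differs from one of the above $R\pi_*\F_p$ by a complex
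with support of smaller dimension.

\sub{1.7.~Proof of Proposition~2.} (i) By (1.1) and (1.6) we may assume that
$X$ is smooth, $G=\F_p$, and $Z$ is a divisor with normal crossings.
\'Etale locally, $Z$ is then a union of coordinate hyperplanes in $\Af^d$.
Both sides satisfy Mayer--Vietoris for closed covers of $Z$, so we may assume
that $Z$ is a coordinate subspace. By composition we may assume that it is a
hyperplane. This case follows from (1.1.2) and the first equality in (1.5.1).
\sk
(ii) Let $j$ be the inclusion of the complement of a smooth divisor $E$ in a
smooth variety $X'$. We first show that
$$\RR(Rj_*\F_p)\simto Rj_*\RR(\F_p).\leqno(1.7.1)$$
This is \'etale local, so we may assume that
$(X',E)=(\PP^1\times Y,\infty\times Y)$ with $Y$ smooth. The cone is supported
on $\infty\times Y$, and it suffices to show that its direct image to $Y$
vanishes. The direct image of the source is $\RR(\F_p)$ by (1.1.1). So is that
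of the target, by the second equality in (1.5.1). This proves (1.7.1).
\sk
By (1.1.1) and (1.6) we may assume in (ii) that $G=\F_p$, and that $X$ is the
complement of a simple normal crossing divisor $E_1\cup\dots\cup E_m$ in a
smooth proper variety. We use induction on $m$. The case $m=0$ is (1.1.1).
For $m>0$, let $X'$ be the complement of $E_1\cup\dots\cup E_{m-1}$, and
$E=E_m\cap X'$. The assertion holds for $X'$ and $E$ by induction. It follows
for $X$ from (1.7.1) and the Gysin triangle
$\F_p\to Rj_*\F_p\to(\F_p)_E[-1]$. Proposition~2 is proved.

\sect{2. A twisted $A_{\inf}$-complex}
We construct the complex $M$ of Proposition~3, and compute it in the one
example that is needed in Section~3.

\sub{2.1.~Finiteness.} Let $R'$ be a noetherian ring in which $p$ is
nilpotent. Let $Y$ be a smooth separated $R'$-scheme of finite type, and $f$
a function on $Y$. Let $s,w\in R'$ be such that $1+wf$ and $1-(sw)^{p-1}$ are
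invertible, and set
$$\nabla=s\,d+\frac{df}{1+wf}\wedge.$$
Then {\it $(\Om_{Y/R'},\nabla)$ is acyclic outside the critical locus. If the
critical locus is proper over $R'$, then $\RG(Y,(\Om_{Y/R'},\nabla))$ is a
perfect complex, compatible with base change.}
\sk
Indeed, outside the critical locus we can choose \'etale coordinates
$f,x_2,\dots,x_d$. The complex is then the Koszul complex of the commuting
operators $s\vartheta+1$ and $s\partial_{x_i}$, where
$\vartheta=(1+wf)\partial_f$. Modulo $p$ we have
$(s\vartheta)^p=(sw)^{p-1}s\vartheta$. The polynomial $x^p-(sw)^{p-1}x$ takes
an invertible value at $x=-1$. So $s\vartheta+1$ is invertible modulo $p$, and
hence invertible.
\sk
The hypercohomology is computed by a bounded \v Cech complex of flat
$R'$-modules, which commutes with base change. Perfectness can be checked
modulo $p$. There $\nabla$ is linear over the relative Frobenius, so the
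cohomology sheaves are coherent on the Frobenius twist of $Y$. They have
proper support. The hypercohomology is therefore finitely generated, and the
assertion follows.

\sub{2.2.~D\'ecalage.} For a complex $K$ without $a$-torsion, we normalize the
d\'ecalage functor by
$$(\eta_aK)^k=\{x\in K^k\mid dx\in aK^{k+1}\},\qquad
\hbox{with differential }d/a.$$
Multiplication by $a^k$ in degree $k$ gives a morphism $\eta_aK\to K$, which
becomes an isomorphism when $a$ is inverted. By [BMS, \S6] we have
$\eta_{ab}=\eta_b\eta_a$, and $H^k(\eta_aK)$ is the quotient of $H^k(K)$ by
the kernel of $a$. Moreover $x\mapsto[x]$ is a quasi-isomorphism
$$(\eta_aK)/a\to\bigl(H^\bullet(K/a),\beta\bigr),\leqno(2.2.1)$$
where $\beta$ is the Bockstein differential.
\sk
Let $\Uf$ be an affine formal scheme, \'etale over a formal torus over
$\OO_C$, with generic fiber $U$. Let $\Sigma$ be a finite family of units on
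$\Uf$ containing the coordinates. Then $U_\Sigma$ is affinoid perfectoid. Let
$K=K_1(U,\Sigma)$ be the untwisted complex of (1.2). We use the following
results of [BMS, Theorems~8.7, 9.2, 14.1]. The passage from the coordinates to
a larger family $\Sigma$ is in [BMS, \S12.2] and [CeKo, Remarks~3.10, 3.21].
\sk\nin
(a) The natural morphism $(\eta_{\mu_1}K)/\xi\to\eta_{\mu_1}(K/\xi)$ is a
quasi-isomorphism.
\sk\nin
(b) There is an isomorphism of graded algebras
$H^\bullet(\eta_{\mu_1}(K/\xi))\cong\Gamma(\Uf,\Om_{\Uf})$, functorial in
$(\Uf,\Sigma)$, which sends the Kummer class $\omega_h$ to $dh/h$ for each
$h\in\Sigma$.
\sk\nin
(c) Under (a) and (b), the Bockstein differential of $\eta_{\mu_1}K$ with
respect to $\xi$ is the exterior differential.
\sk
Here (a) is the Hodge--Tate comparison transported by the inverse of
Frobenius, and the twists in (b) are trivialized by $\ep$. The normalization
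in (c) agrees with the identity $(\gamma_h-1)[h^\flat]=\mu\,[h^\flat]$.

\sub{2.3.~Proof of Proposition~3.} Let $(\Uf,\Sigma)$ be as in (2.2), with
$\Uf$ open in the completion $\Xf$ of $X$ and $g\in\Sigma$. The differential of
$K_Q=K_Q(U,\Sigma)$ is that of $K$ plus $\la\mu\,\omega_g\wedge$. The operator
$\omega_g\wedge$ anticommutes with the differential of $K$, so it preserves
$\eta_{\mu_1}K$. It induces on cohomology the cup product with the Kummer
class of $g$.
\sk
Since $\mu=\mu_1\xi$, the complexes $\eta_{\mu_1}K_Q$ and $\eta_{\mu_1}K$ have
the same terms, and their differentials differ by $\la\xi\,\omega_g\wedge$.
Thus they coincide modulo $\xi$, and their Bockstein differentials differ by
$\theta(\la)\,\omega_g\wedge$. Applying (2.2.1) to
$\eta_\mu K_Q=\eta_\xi\eta_{\mu_1}K_Q$, and using (a)--(c), we obtain a
functorial quasi-isomorphism
$$(\eta_\mu K_Q)/\xi\to
\bigl(\Gamma(\Uf,\Om_\Uf),\,d+\theta(\la)\,dg/g\,\wedge\bigr).
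\leqno(2.3.1)$$

Choose a finite covering of $\Xf$ by such opens $\Uf_i$, with coordinates
$\Sigma_i$. For a nonempty set $I$ of indices, let
$\Uf_I=\bigcap_{i\in I}\Uf_i$, and let $\Sigma_I$ be the disjoint union of
$\{g\}$ and the $\Sigma_i$ with $i\in I$. The complexes
$\eta_\mu K_Q(U_I,\Sigma_I)$ are strictly functorial in $I$. Define $M$ to be
the total complex of their alternating \v Cech complex. The first isomorphism
of Proposition~3 follows from (2.3.1), and the second from (1.2.1).
\sk
The complex $M$ is derived $(p,\xi)$-complete, by the description of
$H^k(\eta_\mu K_Q)$ in (2.2). It is therefore perfect as soon as its reduction
to $A/(p,\xi)=\OO_C/p$ is perfect. The scheme $X/p$, the function $g$ and the
class of $\theta(\la)$ descend to an artinian subring of $\OO_C/p$, over which
we may assume the critical locus proper. We conclude by (2.1), with $f=g-1$,
$w=1$, and $s=\theta(\la)^{-1}$. Proposition~3 is proved.

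\sub{Example~2.4.} Let $N$ be prime to $p$, and let $\Gamma_N$ be the group of
$N$-th roots of unity. Take
$$g=1+y^N,\qquad X=\Spec\OO_C[y,1/g].$$
We show that {\it the stalk of $\RR_{g^*\K_Q}(\F_p)$ at $y=0$ is concentrated
in degree $1$, where it is the sum of the nontrivial characters of $\Gamma_N$
over $C^\flat$, each taken once.}
\sk
By Proposition~1 this stalk is $M\otimes^L_AC^\flat$. To construct $M$ we use
the covering by $\Xf$ alone, and the family formed by $g$ and the units
$1-y/a$ with $a^N=-1$. The group $\Gamma_N$ permutes this family, so it acts on
$M$ compatibly with the isomorphisms of Proposition~3. Since $M/p$ is perfect
over the local ring $\OO_C^\flat$, and $p\nmid N$, it suffices to prove the
same assertion for $M\otimes^L_A\overline\F_p$.
\sk
The latter is the complex $d+\la\,dg/g$ on $\overline\F_p[y,1/g]$. On the
graded piece of pole order $m\ge1$ along $g=0$, the differential is
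multiplication by $(\la-m)\,dg/g$, which is bijective. So we may use the
subcomplex
$$\overline\F_p[y]\to\overline\F_p[y]\,dy/g,\qquad
y^j\mapsto\bigl(jy^{j-1}+(j+\la N)\,y^{j+N-1}\bigr)dy/g.$$
Here $j+\la N\ne0$. Hence the map is injective, and the forms $y^jdy/g$ with
$0\le j\le N-2$ give a basis of its cokernel. They afford the required
characters.

\sect{3. The formula for vanishing cycles}
We prove Theorem~4, and then Theorem~1. Until (3.4), $\Lc$ is any exponential
local system on an open set $S$ containing $0$, and $\RR_f$ stands for
$\RR_{f^*\Lc}$.

\sub{3.1.~The kernel.} For a constructible complex $G$ on $\Af^1$, let
$\Theta(G)$ be the stalk of $\RR_\Lc(G)$ at $0$. Let $j:\Gm\to\Af^1$ be the
inclusion. We identify local systems on $\Gm$ with finite
$\La[\widehat\Z(1)]$-modules. Let $\pi_N:\Af^1\to\Af^1$ be given by $t=y^N$,
and put
$$J_N:=j_!\La[\Gamma_N],\qquad\Cc_N:=\Cone(J_N\to\La),$$
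where the morphism is the trace. The traces also make the $\Cc_N$ into a
projective system, ordered by divisibility.
\sk
Suppose first that $p\nmid N$. Near $0$ we have $\Lc/p\cong z^*\K_Q/p$ for a
local coordinate $z$, and we may assume $z(0)=1$. The cover $t=y^N$ is locally
isomorphic to the cover $z=1+y^N$, equivariantly. So $\Theta(\pi_{N*}\F_p)$ is
given by Example~2.4. The sheaf $\pi_{N*}\F_p$ is an extension of the
skyscraper sheaf $\F_p$ by $J_N/p$. It follows that
$$\Theta(J_N/p)\cong C^\flat[\Gamma_N][-1]\qquad(p\nmid N).\leqno(3.1.1)$$

Every simple $\La[\widehat\Z(1)]$-module is a summand of some
$\F_p[\Gamma_N]$ with $p\nmid N$. Hence, for all $L$, the complex
$\Theta(j_!L)$ is concentrated in degree $1$. The functor
$T(L):=H^1\Theta(j_!L)$ is therefore exact, and (3.1.1) gives
$\len_BT(L)=\len_\La L$.
\sk
Now let $N$ be arbitrary, with prime-to-$p$ part $N'$, and set
$T_N:=T(\La[\Gamma_N])$. By exactness,
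$$T(L)=T_N\otimes_{\La[\Gamma_N]}L\leqno(3.1.2)$$
for $\La[\Gamma_N]$-modules $L$. Taking $L=\F_p[\Gamma_{N'}]$, we see that
$T_N$ is cyclic modulo the radical of $B[\Gamma_N]$. Thus $T_N$ is cyclic, and
comparing lengths shows that it is free of rank one over $B[\Gamma_N]$.
The transition maps are surjective, and units lift along surjections of
artinian rings. So we can choose a compatible system of generators
$\kappa_N\in T_N$.
\sk
By Proposition~1, $\RR_\Lc(\Cc_N)$ is the skyscraper sheaf at $0$ with stalk
$T_N$, in degree $0$. We regard $\kappa_N$ as a section of it over $S$.

\sub{3.2.~The comparison morphism.} Let $X$, $f$, $G$ be as in Theorem~1, and
put $i=i_0$. Let $j_N$ be the \'etale morphism to $X$ obtained by adjoining an
$N$-th root of $f$ on $X\setminus X_0$. As in [KaSc, \S8.6], we express
vanishing cycles by means of a kernel. Set
$$\Phi_NG:=R{\mathcal H}om(f^*\Cc_N,G)=\Cone(G\to Rj_{N*}j_N^*G)[-1].$$
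Then $\varinjlim_Ni^*\Phi_NG=\varphi_fG[-1]$, and all these complexes are
constructible [De2]. The cones of $i^*\Phi_NG\to\varphi_fG[-1]$ are
constructible and uniformly bounded below, and their inductive limit is zero.
So each of them maps by zero to a later one. Applying $\RR$ and
Proposition~2(i), we get
$$\varinjlim_N\,i^*\RR(\Phi_NG)\simto\RR(\varphi_fG)[-1].\leqno(3.2.1)$$
Multiplication by $f^*\kappa_N$, followed by evaluation, defines morphisms
$$\RR(\Phi_NG)\to\RR_f(\Phi_NG\otimes^L f^*\Cc_N)\to\RR_f(G)$$
which are compatible as $N$ varies. By (3.2.1) they give
$$b_G:\RR(\varphi_fG)[-1]\to i^*\RR_f(G).$$
Let $\Delta_f(G)$ be the cone of $b_G$. We shall show that it vanishes.
\sk
The functor $\Delta_f$ is exact and commutes with \'etale pull-back. If $\pi$
is proper, then $R\pi_*$ commutes with $\Phi_N$ by adjunction, with $\RR$ and
$i^*$ by (1.1), and with the inductive limit. These isomorphisms are
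compatible with the products by $\kappa_N$. Thus
$$R\pi_*\Delta_{f\circ\pi}(G)=\Delta_f(R\pi_*G).\leqno(3.2.2)$$

\sub{3.3.~The affine line, with parameters.} First let $X=\Af^1$ and $f=t$.
On \'etale neighborhoods of $0$, constructible complexes are generated by
constant sheaves and the sheaves $j_!L$. For a constant sheaf, both the source
and the target of $b_G$ vanish. For $G=j_!L$, the source is $L\otimes_\La B$ in
degree $1$. If $N$ is divisible enough, an element $l\in L$ defines
$$\Cc_N\to J_N[1]\to G[1],$$
that is, a section of $\Phi_NG[1]$. By construction, $b_G$ sends it to the
image of $\kappa_N$ under this morphism, which is $\kappa_N\otimes l$ up to
sign in the notation of (3.1.2). Since $\kappa_N$ is a basis of $T_N$, the
morphism $b_G$ is an isomorphism. So $\Delta_t=0$ on $\Af^1$.
\sk
Next let $X=\Af^1\times Y$ with $Y=\Af^d$. We show that
$$\Delta_t(G_0\boxtimes\F_p)=0\leqno(3.3.1)$$
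for any constructible complex $G_0$ of $\F_p$-modules on $\Af^1$. We may take
$n=1$, replacing the $\kappa_N$ by their reductions. By the description of the
simple modules in (3.1), we may assume that $G_0$ is the skyscraper sheaf
$\F_p$, or $\pi_{N*}\F_p$ with $p\nmid N$. Put $G=G_0\boxtimes\F_p$, and let
$V$ be a small affinoid, \'etale over $Y^\an$.
\sk
By smooth base change, $\varphi_tG$ is constant on $Y$. So the cohomology over
$V$ of the source of $b_G$ is the tensor product of $H^*(V,\RR(\F_p))$ with
the cohomology of the source of $b_{G_0}$. The same is true for the targets.
This is clear for the skyscraper sheaf. For $\pi_{N*}\F_p$, Proposition~1 shows
that $\RR_t(G)$ is supported on $0\times Y$. Its cohomology over $0\times V$ is
thus its cohomology over $D\times V$ for a small disc $D$, and we apply (1.2.2)
to $U=\pi_N^{-1}(D)$. Finally $b_G$ is compatible with pull-back from $\Af^1$
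and with products by $H^*(V,\RR(\F_p))$. Hence it is the tensor product of
$b_{G_0}$ with the identity. This gives (3.3.1).

\sub{3.4.~Proof of Theorem~4.} We first prove that $\Delta_f(G)=0$. By (1.6)
and (3.2.2), we may assume that $X$ is smooth, $G=\F_p$, and either $f=0$ or
$X_0$ has normal crossings. If $f=0$, then \'etale locally
$X=0\times\Af^d\subset\Af^1\times\Af^d$, and we apply (3.3.1) to the skyscraper
sheaf. Otherwise, \'etale locally along $X_0$, we have
$$X=\Af^r\times Y,\qquad Y=\Af^d,\qquad f=x_1^{m_1}\cdots x_r^{m_r},$$
with $r\ge1$ and all $m_i\ge1$.
\sk
We use induction on $r$, for all $d$. At a point of $X_0$ outside $0\times Y$,
some $x_i$ is invertible. There $f$ is \'etale locally a monomial in fewer
variables. So $\Delta_f(\F_p)$ is supported on $0\times Y$. Let $X'$ be the
closure of the graph of $f$ in $\PP^r\times\Af^1$, and let $f':X'\to\Af^1$ be
the projection, which is proper. The complex $\Delta_{f'}(\F_p)$ associated
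with $X'\times Y$ is supported on the two disjoint closed subvarieties
$$0\times Y\qquad\hbox{and}\qquad(X'_0\setminus\Af^r)\times Y.$$
It is therefore a direct sum, and the summand on $0\times Y$ is
$\Delta_f(\F_p)$. By (3.2.2), its direct image to $Y$ is
$\Delta_t(Rf'_*\F_p\boxtimes\F_p)$. This is zero by (3.3.1). Since $0\times Y$
maps isomorphically to $Y$, we get $\Delta_f(\F_p)=0$.
\sk
Applying this to $f-c$, we obtain
$i_c^*\RR_f(G)\cong\RR(\varphi_{f-c}G)[-1]$ for each $c\in S(C)$. It remains to
see that $\RR_f(G)$ is supported on finitely many fibers $X_c^\an$. By (1.1.1)
and (1.6) it suffices to treat $G=\F_p$ with $X$ smooth. Then $f$ is smooth
outside finitely many fibers, and Proposition~1 applies. Theorem~4 is proved.

\sub{3.5.~Proof of Theorem~1.} Take $\Lc=\E$ in Theorem~4, pass to cohomology
on $X^\an$, and apply Proposition~2(ii) to $\varphi_{f-c}G$ on each $X_c$.

\sub{3.6.~Monodromy.} Fix $c$, and consider the functions $F_N=y^N(f-c)$ on
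$X\times\Gm$. They are compatible with the \'etale morphisms
$y\mapsto y^{N'}$ and $y\mapsto\zeta y$, for $\zeta\in\Gamma_N$. We have
$$\varinjlim_N\,H^k\bigl((X\times\Gm)^\an,\RR_{F_N}(G\boxtimes\La)\bigr)\cong
H^{k-1}(X_c,\varphi_{f-c}G)\otimes_\La B,$$
and $\widehat\Z(1)$, acting on $y$, acts on the right by the inverse of the
monodromy.
\sk
Indeed, $(x,y)\mapsto(x,F_N)$ is \'etale where $F_N\ne0$. So only the value $0$
contributes to Theorem~1. In the limit over $N$ the function $y^N$ acquires a
compatible system of roots, which identifies the Kummer covers of $F_N$ and of
$f-c$. By smooth base change the vanishing cycles become the pull-back of
$\varphi_{f-c}G$, and the limit of the tori is acyclic. A deck transformation
fixes the roots of $F_N$, so it acts on those of $f-c$ by its inverse.

\sub{Remarks~3.7.} (i) The analogue of (1.7.1) fails for $\RR_f$. For
$j:\Gm\to\Af^1$ and $f=t$, we have $Rj_*\RR_f(\La)=0$, whereas
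$\RR_f(Rj_*\La)\ne0$. This is how the vanishing cycles at infinity disappear
from Theorem~1.
\sk
(ii) The following heuristic, which is not used above, explains the choice of
$\E$. Over $B_{\rm dR}$ the operator $\gamma$ behaves like
$q^{z\partial_z}$, and $z=e^t$. So $f^*\E$ corresponds to $d-u^{-1}df\wedge$,
where $u=\log q/\log Q_0$ is a uniformizer of $B_{\rm dR}$.

\sect{4. Torsion in the vanishing cohomology}
We deduce Theorem~2 by two successive specializations. We then prove the
opposite inequality under the hypotheses of Theorem~3.

\sub{4.1.~Lengths.} Let $\V$ be a valuation ring of rank one, with $v(p)=1$.
A finitely presented $\V/p^n$-module has the form $\bigoplus\V/a_i$. Its
normalized length $\ell=\sum v(a_i)$ is additive in exact sequences. It equals
the least valuation of the maximal minors of a presentation over $\V$.
\sk
Let $R'$ be a ring, and $M$ a bounded complex of finite free
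$R'/p^n$-modules. Lift the matrix of $d^k$ to $R'$. Let $I_k\subset R'$ be the
ideal of maximal minors of the matrix $(d^k\mid p^n\cdot{\rm id})$, which
presents ${\rm Coker}\,d^k$. For a homomorphism $\alpha:R'\to\V$, the exact
sequence
$$0\to H^k\to{\rm Coker}\,d^{k-1}\to M^{k+1}\to{\rm Coker}\,d^k\to0,$$
formed after base change, gives
$$\ell H^k(M\otimes_\alpha\V/p^n)=v(\alpha I_{k-1})+v(\alpha I_k)
-n\,{\rm rank}\,M^{k+1}.\leqno(4.1.1)$$

\sub{4.2.~Proof of Theorem~2.} First let $X$, $g$, $\la$ be as in
Proposition~3. We show that
$$\len H^k_\varphi(X_C,g;\La)\le
\ell H^k\bigl(X/p^n,(\Om,\,d+\theta(\la)\,dg/g\,\wedge)\bigr).
\leqno(4.2.1)$$
The vanishing cycles of $g$ are supported on the critical locus. As this locus
is proper over $\OO_C$, its analytic generic fiber is contained in $\Xf_\eta$.
So Theorem~4, applied to $\K_Q$ on $\T$, and Proposition~2(ii) give
$$H^k(M\otimes^L_AB)\cong H^k_\varphi(X_C,g;\La)\otimes_\La B.$$
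Apply (4.1.1) to $M/p^n$ and the two homomorphisms $A\to W(C^\flat)$ and
$\theta:A\to\OO_C$. We have $A\cap p^lW(C^\flat)=p^lA$. So the valuation of an
element of $A$ in $W(C^\flat)$ is at most the valuation of its image by
$\theta$. This proves (4.2.1).
\sk
Now let $X$ and $f$ be as in Theorem~2, with critical locus $Z$. Denote by
$s_0$ the given element of $R$, and let $s,w$ be variables. Since $Z$ is
proper, there is $h_0\in R[s,w]$, invertible at $(s_0,0)$, such that over
$R':=R[s,w][1/h_0]$ the element $1-(sw)^{p-1}$ is invertible and $1+wf$ is
invertible on $Z$. Consider the complex of (2.1) on the open subscheme of
$X\otimes_RR'/p^n$ where $1+wf$ is invertible. Its hypercohomology is perfect.
After changing $h_0$, it is represented by a bounded complex $M'$ of finite
free $R'/p^n$-modules.
\sk
Each nonzero minor occurring in (4.1.1) for $M'$ is, up to a power of $h_0$,
the product of an element of $R$ with a polynomial whose reduction is nonzero.
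Choose $s_1,w_1\in W(\overline\F_p)$ such that these finitely many polynomials,
and also $s\,w\,h_0$, take unit values at $(s_1,w_1)$. The valuation of each
minor at $(s_1,w_1)$ is then at most its valuation at $(s_0,0)$. So by (4.1.1),
$$\ell H^k(M'|_{(s_1,w_1)})\le\ell H^k(M'|_{(s_0,0)}),\leqno(4.2.2)$$
where both fibers are taken over $\OO_C/p^n$.
\sk
The right-hand side of (4.2.2) is the right-hand side of Theorem~2. Put
$g=1+w_1f$ and $\la=(s_1w_1)^{-1}\in W(\overline\F_p)\subset A$. Then $\la$ is
non-resonant, and the open subscheme of $X\otimes_R\OO_C$ where $g$ is
invertible contains the critical locus. Multiplication by $s_1^{-j}$ in degree
$j$ identifies the complex defining $M'|_{(s_1,w_1)}$ with the complex in
(4.2.1). The functions $f$ and $g$ have the same vanishing cohomology. So
Theorem~2 follows from (4.2.1) and (4.2.2).

\sub{4.3.~Proof of Corollary~1.} Let $b$ be the rank of
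$H^k(X,(\Om,df\wedge))$. By the Barannikov--Kontsevich theorem in the form of
[Sab], it is also the rank of $H^k_\varphi(X_C,f;\Z)$. The hypothesis and
Theorem~2, with $s=0$ and $n=1$, give $\dim H^k_\varphi(X_C,f;\F_p)\le b$.
The universal coefficient formula now excludes $p$-torsion in degrees $k$ and
$k+1$.

\sub{4.4.~The smooth proper case.} We recall a consequence of the theorem of
Fontaine--Messing and Kato, see [FoMe], [Ka], and [BrMe, \S3]. Let $e=1$, and
let $Y$ be smooth and proper over $R$. Then
$$\len H^k(Y_C,\La)=\sum_j\len_RH^{k-j}(Y/p^n,\Omega^j)\leqno(4.4.1)$$
for $k\le p-2$. Indeed, in this range $H^k_{\rm dR}(Y/p^n)$ is a
Fontaine--Laffaille module whose graded pieces are the groups on the right.
The associated Galois module is $H^k(Y_C,\La)$, and has the same length. If
$Y_C$ is of pure dimension at most $p-2$, then (4.4.1) holds for all $k$, by
Poincar\'e duality and by Serre duality over the self-injective ring $R/p^n$.

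\sub{4.5.~Proof of Theorem~3.} We may replace $R$ by a finite unramified
extension. Let $\Zb$ be the critical locus of $\fb$. Its image in $\PP^1_R$ is
closed and does not contain the special fiber. So we can choose four
$R$-points of $\PP^1$ outside this image, with distinct reductions. Let $f'$ be
the composition of $\fb$ with a coordinate on $\PP^1_R$ whose pole is one of
these points. It is regular in a neighborhood of $\Zb$.
\sk
Let $Z'$ be a union of connected components of $\Zb$. On a neighborhood of
$Z'$ which contains no other critical point, let $a(Z')$ be the length of
$H^k$ of the Koszul complex of $f'$ modulo $p^n$. Let $b(Z')$ be the length of
$H^k_\varphi$ with coefficients in $\La$. Both numbers are additive in $Z'$,
and Theorem~2 gives $b(Z')\le a(Z')$. The critical locus $Z$ of $f$ on $X$ is
open and closed in $\Zb$. Near $Z$, the functions $f$ and $f'$ have isomorphic
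Koszul complexes and the same vanishing cycles. So, to get $a(Z)=b(Z)$, it
suffices to prove that
$$a(\Zb)\le b(\Zb).\leqno(4.5.1)$$

Let $E\to\PP^1_R$ be the double cover branched at the four points. It is an
elliptic curve over $R$. Let $\sigma$ generate its invariant differentials.
For $N$ prime to $p$, let $h_N:Y_N\to E$ be the base change of $\fb$ by
$$E\buildrel[N]\over\longrightarrow E\longrightarrow\PP^1_R.$$
This composition is finite \'etale of degree $2N^2$ outside the four points,
and $\fb$ is smooth over a neighborhood of those points. Hence $Y_N$ is smooth
and proper over $R$, and the critical locus of $h_N$ is the preimage of $\Zb$.
Near it, $h_N^*\sigma$ is a unit times the pull-back of $df'$. The direct image
by $f'$ of the Koszul complex modulo $p^n$ has cohomology sheaves of finite
length. So flat base change gives
$$\len_RH^k\bigl(Y_N/p^n,(\Om,h_N^*\sigma\wedge)\bigr)=2N^2\,a(\Zb).$$
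Filter this complex by the degree of forms, and apply (4.4.1) to $Y_N$. We get
$$2N^2\,a(\Zb)\le\len H^k(Y_{N,C},\La).\leqno(4.5.2)$$

We estimate the right-hand side topologically. Let $D\subset E(\C)$ be a
closed topological disc containing all the critical values of $h_N$ in its
interior, and let $x\in\partial D$. Then
$$H^k\bigl(h_N^{-1}(D),h_N^{-1}(x);\La\bigr)$$
is the total vanishing cohomology of $h_N$, and has length $2N^2\,b(\Zb)$. The
torus $E(\C)$ is obtained from $D$ by attaching two $1$-cells and one $2$-cell.
Over each of these cells $h_N$ is a trivial fibration, whose fiber is
homeomorphic to the general fiber $F$ of $\fb$. Therefore
$$\len H^k(Y_{N,C},\La)\le2N^2\,b(\Zb)+4\len H^*(F,\La).\leqno(4.5.3)$$
Combining (4.5.2) and (4.5.3) and letting $N\to\infty$, we obtain (4.5.1).
This proves the equality of lengths.
\sk
It remains to compare the integral groups. They are the cohomology groups of
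two perfect complexes over $R$, whose reductions modulo $p^n$ have no
cohomology in negative degrees. For either complex, let $r_j$ be the rank of
$H^j$, and let $t_j(n)$ be the length of its torsion submodule modulo $p^n$.
Then $t_0(n)=0$, and the $j$-th cohomology modulo $p^n$ has length
$$n\,r_j+t_j(n)+t_{j+1}(n).$$
We have shown that these lengths agree for the two complexes, for all $n$ and
all $j\le k$. Taking $n$ large gives the equality of the $r_j$. Induction on
$j$ then gives the equality of the functions $t_j$. These data determine $H^k$
up to isomorphism, and Theorem~3 is proved.

\begin{thebibliography}{AnLB}
\bibitem[AnLB]{AnLB} J.~Ansch\"utz and A.-C.~Le Bras, A Fourier transform for
Banach--Colmez spaces, arXiv:2111.11116.
\bibitem[BeRo]{BeRo} L.~Berger and S.~Rozensztajn, Decompletion of cyclotomic
perfectoid fields in positive characteristic, Ann. H. Lebesgue 5 (2022).
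\bibitem[Bh]{Bh} B.~Bhatt, Algebraic geometry in mixed characteristic,
Proceedings of the ICM 2022.
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, Integral $p$-adic Hodge
theory, Publ. Math. IHES 128 (2018), 219--397.
\bibitem[BrMe]{BrMe} C.~Breuil and W.~Messing, Torsion \'etale and crystalline
cohomologies, Ast\'erisque 279 (2002), 81--124.
\bibitem[CeKo]{CeKo} K.~\v Cesnavi\v cius and T.~Koshikawa, The
$A_{\inf}$-cohomology in the semistable case, Compos. Math. 155 (2019),
2039--2128.
\bibitem[De1]{De1} P.~Deligne, SGA~7, Expos\'es XIII and XIV, Lecture Notes in
Math. 340, Springer, 1973.
\bibitem[De2]{De2} P.~Deligne, Th\'eor\`emes de finitude en cohomologie
$\ell$-adique, in SGA~$4\frac12$, Lecture Notes in Math. 569, Springer, 1977.
\bibitem[FoMe]{FoMe} J.-M.~Fontaine and W.~Messing, $p$-adic periods and
$p$-adic \'etale cohomology, Contemp. Math. 67 (1987), 179--207.
\bibitem[Hu]{Hu} R.~Huber, \'Etale cohomology of rigid analytic varieties and
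adic spaces, Vieweg, 1996.
\bibitem[Ka]{Ka} K.~Kato, On $p$-adic vanishing cycles (application of ideas
of Fontaine--Messing), Adv. Stud. Pure Math. 10 (1987), 207--251.
\bibitem[KaSc]{KaSc} M.~Kashiwara and P.~Schapira, Sheaves on manifolds,
Springer, 1990.
\bibitem[KoSo]{KoSo} M.~Kontsevich and Y.~Soibelman, Cohomological Hall
algebra, exponential Hodge structures and motivic Donaldson--Thomas
invariants, Commun. Number Theory Phys. 5 (2011), 231--352.
\bibitem[LRZ]{LRZ} S.~Li, E.~Reinecke and B.~Zavyalov, Relative Poincar\'e
duality in nonarchimedean geometry, arXiv:2410.08200.
\bibitem[Mo]{Mo} T.~Mochizuki, A generalization of Barannikov--Kontsevich
theorem, arXiv:2508.18690.
\bibitem[MoTs]{MoTs} M.~Morrow and T.~Tsuji, Generalised representations as
$q$-connections in integral $p$-adic Hodge theory, arXiv:2010.04059.
\bibitem[OgVo]{OgVo} A.~Ogus and V.~Vologodsky, Nonabelian Hodge theory in
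characteristic $p$, Publ. Math. IHES 106 (2007), 1--138.
\bibitem[Ra]{Ra} L.~Ramero, On a class of \'etale analytic sheaves,
J. Algebraic Geom. 7 (1998), 405--504.
\bibitem[Sab]{Sab} C.~Sabbah, On a twisted de Rham complex, Tohoku Math. J. 51
(1999), 125--140.
\bibitem[SaSa]{SaSa} C.~Sabbah and M.~Saito, Kontsevich's conjecture on an
algebraic formula for vanishing cycles of local systems, Algebr. Geom. 1
(2014), 107--130.
\bibitem[Sc1]{Sc1} P.~Scholze, $p$-adic Hodge theory for rigid-analytic
varieties, Forum Math. Pi 1 (2013), e1; Corrigendum, 4 (2016), e6.
\bibitem[Sc2]{Sc2} P.~Scholze, Perfectoid spaces: a survey, Current
Developments in Mathematics 2012, 193--227.
\bibitem[Zh]{Zh} Z.~Zhang, De Rham--Higgs comparison for mixed Hodge modules
in positive characteristic, arXiv:2507.15175.
\end{thebibliography}
\end{document}
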